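\documentclass[reqno]{amsart}
\usepackage[letterpaper,hmarginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bbS}{\mathbb S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fk}{\mathfrak k}
\newcommand{\iu}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Cov}{\operatorname{Cov}}
\renewcommand{\Im}{\operatorname{Im}}

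\title{Many-Body Mobility Edge for the Quantum $p$-Spin Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $p$-spin glass in a transverse field has delocalized and localized eigenvectors at different energy densities. When $p$ is large and the field is weak, both being fixed as the number of spins tends to infinity, we locate the transition up to a factor $1+o_p(1)$. It occurs at the energy densities $\pm\sqrt{2\ln p/p}$, which correspond to the dynamical glass transition of the classical model. Our delocalization theorem holds for every $p\ge2$ and every nonzero field. In particular, it rules out many-body localization in the quantum Sherrington--Kirkpatrick model above the classical critical temperature. The proof identifies the limit of a single spin as a self-consistent spin-boson model, and uses a scattering argument to show that the conserved quantities of this model are functions of a static field.
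\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
A mobility edge is an energy that separates the localized eigenvectors of a disordered Hamiltonian from the delocalized ones \cite{And58}. Interacting systems have been predicted to show a similar transition at an extensive energy \cite{BAA06}. On one side of such a \emph{many-body mobility edge}, local observables take their thermal values in a typical eigenstate. On the other side they do not, and the system remembers its initial condition forever.

A system of $n$ spins can be viewed as a tight-binding model on the graph of its $2^n$ configurations, and trees have long served as substitutes for this graph \cite{AGKL97}. For these substitutes the transition has been established. Building on \cite{AW13}, Aggarwal and Lopatto \cite{AL25} proved that mobility edges exist on the Bethe lattice of large degree, and Liu and Lopatto \cite{LL26} transferred this result to random regular graphs. These works rely on the independence of the potential at different vertices. A Hamiltonian with few-body interactions has only polynomially many random parameters for exponentially many configurations, so this independence is lost in the many-body problem itself.

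The standard models with few-body interactions in which a many-body mobility edge is expected are mean-field spin glasses in a transverse field. (For short-range interactions, its existence is disputed \cite{DHMS16}.) Baldwin, Laumann, Pal, and Scardicchio \cite{BLPS17} predicted that the eigenstates of the $p$-spin model are confined to single clusters of configurations at low temperature, even in part of the paramagnetic phase, and are thermal at high temperature. Delocalization in the Sherrington--Kirkpatrick (SK) model $p=2$ was predicted in \cite{Bur17}. The limit $p=\infty$ is the quantum random energy model, whose potential is again independent; see \cite{LPS14,FFI19,BFSTV21} for its predicted phase diagram and \cite{MW23} for theorems on its low-lying states.

For few-body interactions, the rigorous results we know of concern the localized side. Imbrie \cite{Imb16} proved localization in strongly disordered spin chains under an assumption on level statistics. Closest to our work, Yin and Lucas \cite{YL24} proved that all eigenstates below some energy density are localized for weak quantum perturbations of certain classical error-correcting codes. We are not aware of a disordered Hamiltonian with few-body interactions for which localized and delocalized eigenstates have both been shown to occur, at different energy densities of one thermodynamic phase.

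We prove that the $p$-spin model is such a Hamiltonian, and we determine the position of the transition asymptotically for large $p$.

\subsection{Main Result}
Fix an integer $p\ge2$ and a real number $\Gamma>0$. Let $\Sigma_n=\{-1,1\}^n$ and $N=2^n$. On $\ell^2(\Sigma_n)$, let $Z_i$ be multiplication by $\sigma_i$, and let $X_i$ flip the $i$th spin. Given independent standard Gaussian variables $J_{i_1\dots i_p}$, we define
\begin{equation}\label{e:H}
H=-\Gamma\sum_{i=1}^nX_i+U,\qquad
U=n^{-(p-1)/2}\sum_{i_1,\dots,i_p=1}^nJ_{i_1\dots i_p}Z_{i_1}\cdots Z_{i_p}.
\end{equation}
Thus $H$ is a tight-binding model on the hypercube, with a Gaussian potential satisfying
\[
\E\big[U(\sigma)U(\sigma')\big]=nR(\sigma,\sigma')^p,\qquad R(\sigma,\sigma')=\frac1n\sum_{i=1}^n\sigma_i\sigma_i'.
\]
All limits are taken as $n\to\infty$, with the other parameters fixed.

Let $(\lambda_k,\psi_k)_{k=1}^N$ be any real orthonormal eigendecomposition of $H$. We select an energy density by fixing $\beta>0$ and letting $(\lambda^{(\beta)},\psi^{(\beta)})$ equal $(\lambda_k,\psi_k)$ with probability $e^{-\beta\lambda_k}/\cZ$, where $\cZ=\Tr e^{-\beta H}$. For $\beta<2^{-1/2}$ and $\Gamma\le1/100$, we show in Lemma~\ref{l:Z} that
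\begin{equation}\label{e:energy}
\lim_{n\to\infty}\P\Big(\big|n^{-1}\lambda^{(\beta)}+\beta\big|\le2\sqrt\Gamma\Big)=1.
\end{equation}
The matrices $H$ and $-(Z_1\cdots Z_n)H(Z_1\cdots Z_n)$ have the same law, so our results also apply to the upper half of the spectrum.

To measure the spread of a unit vector $\psi$, we use the overlap of two independent samples from $\psi^2$, and set
\[
Q(\psi)=\sum_{\sigma,\sigma'}\psi(\sigma)^2\psi(\sigma')^2R(\sigma,\sigma')^2=\frac1{n^2}\sum_{i,j=1}^n\langle\psi,Z_iZ_j\psi\rangle^2.
\]
If $\psi$ is constant, then $Q(\psi)=1/n$. If $\psi$ is supported near one configuration, then $Q(\psi)$ is close to one. The Cauchy--Schwarz inequality also gives $\sum_{\sigma'}\psi(\sigma')^2R(\sigma,\sigma')^2\le Q(\psi)^{1/2}$ for every $\sigma$. Hence, when $Q(\psi)\to0$, every Hamming ball of radius $(1/2-\eps)n$ has vanishing mass.

\begin{definition}
A unit vector $\psi$ is \emph{localized with width $w$} if there exists $\sigma\in\Sigma_n$ such that
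\[
\sum_{\sigma':\,|R(\sigma,\sigma')|\ge1-w}\psi(\sigma')^2\ge1-2^{-n}.
\]
We say that \emph{localization holds at $\beta$ with width $w$} if $\psi^{(\beta)}$ has this property with probability tending to one. We say that \emph{delocalization holds at $\beta$} if $Q(\psi^{(\beta)})\to0$ in probability.
\end{definition}

The absolute value accounts for the symmetry $\sigma\mapsto-\sigma$ when $p$ is even. For odd $p$, our proof gives localization without it. Our main result is the following.

\begin{theorem}\label{t:main}
For every $\delta\in(0,1)$, there exists $p_0(\delta)$ such that for every $p\ge p_0$ there is a constant $\Gamma_0(\delta,p)>0$ with the following property. Fix $0<\Gamma\le\Gamma_0$, and let
\[
\fB=\sqrt{\frac{2\ln p}{p}}.
\]
Then delocalization holds at every $\beta\in(0,(1-\delta)\fB)$, and localization holds with width $1/p$ at every $\beta\ge(1+\delta)\fB$.
\end{theorem}

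By \eqref{e:energy}, the transition takes place near the energy $-\fB n$. It lies inside the paramagnetic phase: for all $\beta<2^{-1/2}$, two samples from the Gibbs state have vanishing overlap (Lemma~\ref{l:Z}). The delocalized eigenvectors reproduce this thermal behavior. The localized ones do not, and so violate eigenstate thermalization.

The delocalization statement requires neither large $p$ nor small $\Gamma$. With $g$ a standard Gaussian variable, define
\begin{equation}\label{e:betad}
\begin{gathered}
F(x)=\E\tanh^2\big(x+\sqrt x\,g\big),\\
\beta_d(p)=\inf\big\{\beta>0:\ q\le F(\beta^2pq^{p-1})\text{ for some }q\in(0,1]\big\}.
\end{gathered}
\end{equation}
This is the predicted threshold of the dynamical glass transition in the classical model \cite{KT87}.

\begin{theorem}\label{t:deloc}
For every $p\ge2$ and $\Gamma>0$, delocalization holds at every $0<\beta<\min\{\beta_d(p),2^{-1/2}\}$.
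\end{theorem}

For $p=2$, this range is $0<\beta<2^{-1/2}$, which in our normalization is the whole high-temperature phase of the classical SK model. The next theorem, combined with the previous one, shows that both phases also occur for fields that do not shrink with $p$.

\begin{theorem}\label{t:uniform}
There exist absolute constants $p_1$ and $\Gamma_1>0$ such that, for all $p\ge p_1$ and $0<\Gamma\le\Gamma_1$, localization holds with width $10^{-3}$ at every $\beta\ge1/2$.
\end{theorem}

\subsection{Proof Ideas}
As in \cite{LL26}, we prove delocalization by analyzing a limiting model and transferring the result to finite size. The limit here is a single spin coupled to a bosonic bath, which represents the other spins. If $\mu$ is the spectral measure of the spin's autocorrelation function, then the bath has spectral measure $\nu=p\mu^{*(p-1)}$. This self-consistent description goes back to Bray and Moore \cite{BM80}. By Mazur's inequality \cite{Maz69}, it suffices to prove that $\mu$ has no atoms.

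This is an ergodicity statement for a spin-boson model. The classical theorems on return to equilibrium \cite{JP96,BFS00} assume weak coupling and a regular bath spectrum, while we have no a priori information on $\nu$. Our main new idea is that self-consistency can replace both assumptions. An atom of $\mu$ produces an operator $O$ that is conserved up to a phase. Such an operator commutes with the incoming and the outgoing radiation, whose difference is emitted by the spin. We deduce that the spectral measure of $[Z,O]$ is singular with respect to $\nu$ away from zero. This is a variant of the method of asymptotic fields (see, e.g., \cite{DG99}) that tolerates singular baths. But the same spectral measure is dominated by $\mu$, and the presence of an atom forces $\mu\ll p\mu^{*(p-1)}=\nu$. It follows that $O$ commutes with all observables, and is therefore a function of the static part of the bath. A Gaussian computation then leads to the inequality in \eqref{e:betad}.

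For localization, we follow the strategy of Yin and Lucas \cite{YL24}, which combines energy barriers with the absence of resonances. The barriers are provided by the soft overlap gap property, which El Alaoui \cite{ElA24} proved down to the threshold $\fB$. We include a proof of the form we need. Resonances are excluded using a single Gaussian direction, which moves all levels inside a barrier faster than all levels outside it.

Several questions remain open. We do not show that there is a single critical point at fixed $p$, and the window of relative width $2\delta$ in Theorem~\ref{t:main} may contain an intermediate phase. Our constant $\Gamma_0$ is exponentially small in $p$. We also do not treat $\beta=0$ or the eigenvalue statistics.

\section{Proof Outline}

\subsection{Notation and Conventions}
We fix $\beta>0$ and write $\bbS=\R/\beta\mathbb Z$. Double integrals are over $\bbS^2$ unless we indicate otherwise. A \emph{path} is a function $z\colon\bbS\to\{-1,1\}$ with finitely many jumps. Let $P$ be the probability measure on paths that has density $\Gamma^k/(2\cosh\beta\Gamma)$ on paths with $k$ jumps. The reference measure here is Lebesgue measure on the ordered jump times and counting measure on $z(0)$. For a bounded symmetric kernel $\kappa$, we define the probability measure
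\[
P_\kappa(dz)\propto\exp\Big(\frac12\iint\kappa(\tau,\tau')z(\tau)z(\tau')\,d\tau\,d\tau'\Big)P(dz),
\]
and we write $E_\kappa$ for its expectation.

A finite measure $\mu$ on $\R$ is \emph{balanced} if $\mu(-d\omega)=e^{-\beta\omega}\mu(d\omega)$. Convolutions of balanced measures are balanced. For such $\mu$ and $\tau\in[0,\beta]$, we set $\hat\mu(\tau)=\int e^{-\tau\omega}\mu(d\omega)$. Since $\hat\mu(\beta-\tau)=\hat\mu(\tau)$, this defines an even function on $\bbS$, which we identify with the kernel $\hat\mu(\tau-\tau')$. It determines $\mu$.

\subsection{The Self-Consistent Equation}
\begin{definition}
A balanced probability measure $\mu$ with finite second moment is \emph{self-consistent} if
\[
\hat\mu(\tau)=E_\kappa\big[z(0)z(\tau)\big]\quad\text{for all }\tau,\qquad\text{where }\kappa=p\hat\mu^{\,p-1}.
\]
\end{definition}

For $k\in\{1,2\}$, we define balanced probability measures by
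\begin{equation}\label{e:mun}
\mu_n^{(k)}=\frac1{n^k\,\E\cZ}\sum_{i_1,\dots,i_k}\E\sum_{a,b=1}^Ne^{-\beta\lambda_a}\langle\psi_b,Z_{i_1}\cdots Z_{i_k}\psi_a\rangle^2\,\delta_{\lambda_b-\lambda_a}.
\end{equation}
The next two statements are proved in Section~\ref{s:limit}.

\begin{proposition}\label{p:limit}
Every sequence of values of $n$ has a subsequence along which $\mu_n^{(1)}\to\E[\mu]$ and $\mu_n^{(2)}\to\E[\mu*\mu]$ weakly, for some random self-consistent measure $\mu$.
\end{proposition}

\begin{lemma}\label{l:Z}
Suppose that $\beta<2^{-1/2}$. Then the random variables $\E[\cZ]/\cZ$ are tight. The overlap of two independent samples from the diagonal of $e^{-\beta H}/\cZ$ tends to zero in probability. If $\Gamma\le1/100$, then \eqref{e:energy} holds.
\end{lemma}

The following proposition is the central step of the paper. Its proof occupies Section~\ref{s:atoms}.

\begin{proposition}\label{p:atoms}
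If a self-consistent measure $\mu$ has an atom, then its only atom is at zero, and $q=\mu(\{0\})$ satisfies $q\le F(\beta^2pq^{p-1})$.
\end{proposition}

\subsection{A Criterion for Localization}
Set $\varrho=R$ if $p$ is odd and $\varrho=|R|$ if $p$ is even, so that $R^p=\varrho^p$. Given $r\in(0,1/8)$ and $b>0$, we call $\sigma$ \emph{protected} if
\[
U(\sigma')\ge U(\sigma)+bn\qquad\text{whenever}\qquad1-4r\le\varrho(\sigma,\sigma')\le1-2r.
\]
Let $\mathcal U$ be the set of unprotected configurations. Let $\cZ_0(\beta)=\sum_\sigma e^{-\beta U(\sigma)}$, and let $G_\beta(\sigma)=e^{-\beta U(\sigma)}/\cZ_0(\beta)$ be the classical Gibbs measure. The next two statements are proved in Section~\ref{s:loc}.

\begin{proposition}\label{p:loc}
Suppose that $\Gamma\le2^{-1-40/r}b$. With probability tending to one, the conditional probability given $H$ that $\psi^{(\beta)}$ is not localized with width $4r$ is at most $2e^{2\beta\Gamma n}G_\beta(\mathcal U)$.
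\end{proposition}

\begin{lemma}\label{l:barrier}
For every $\delta\in(0,1)$, there exist $K\in(0,1/4)$ and $c_0>0$ such that the following holds for all sufficiently large $p$. Let $(r,b,\beta_0)=(K/p,\,K^2\fB,\,(1+\delta)\fB)$. Then for every $\beta\ge\beta_0$,
\[
\lim_{n\to\infty}\P\big(G_\beta(\mathcal U)\le e^{-c_0\beta_0\beta n}\big)=1.
\]
The same conclusion holds for $(r,b,\beta_0)=(10^{-4},1/16,1/2)$, with an absolute constant $c_0$.
\end{lemma}

\subsection{Proof of Main Results}
\begin{proof}[Proof of Theorem~\ref{t:deloc}]
Keeping only the terms with $a=b$ in \eqref{e:mun}, we obtain
\[
\E\Big[\frac{\cZ}{\E\cZ}\,Q\big(\psi^{(\beta)}\big)\Big]\le\mu_n^{(2)}(\{0\}).
\]
Since $\beta<\beta_d$, Proposition~\ref{p:atoms} shows that no self-consistent measure has an atom. By Proposition~\ref{p:limit}, every subsequential limit of $\mu_n^{(2)}$ therefore gives no mass to the closed set $\{0\}$. Hence the right side tends to zero. The tightness in Lemma~\ref{l:Z} completes the proof.
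\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and \ref{t:uniform}]
The localization statements follow from Proposition~\ref{p:loc} and Lemma~\ref{l:barrier}, provided that $\Gamma\le\min\{2^{-1-40/r}b,\,c_0\beta_0/4\}$. By Theorem~\ref{t:deloc}, it remains to show that $\beta_d\ge(1-\delta)\fB$ for large $p$.

Let $\xi=x+\sqrt x\,g$. Since $F(x)$ is the second moment of the conditional mean of a uniform sign observed in Gaussian noise, $F$ is increasing and $F(x)=\E\tanh\xi$. Gaussian integration by parts then gives $F(x)\le\E[\xi\tanh\xi]=x$. In particular, $\beta_d\ge p^{-1/2}$, as used above for $p=2$. For $x\ge1$, we also have
\[
1-F(x)\ge\cosh^{-2}(1)\,\P(0\le\xi\le1)\ge c\,x^{-1/2}e^{-x/2}.
\]
Suppose that $\beta\le(1-\delta)\fB$ and $0<q\le F(\beta^2pq^{p-1})$. For large $p$, we get $q\le F(2(1-\delta)\ln p)\le1-p^{-1+\delta/2}$. Therefore $1\le\beta^2pq^{p-2}\le2\ln p\cdot\exp(-p^{\delta/2}/2)$, which is false for large $p$.
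\end{proof}

\begin{remark}
The two phases also differ dynamically. Let $\bar Z_{i,T}=T^{-1}\int_0^Te^{\iu tH}Z_ie^{-\iu tH}dt$, and let $M_T$ be the Gibbs expectation of $n^{-1}\sum_i\bar Z_{i,T}^2$. Then $\E[\cZ M_T]/\E\cZ$ is the integral of $(2\sin(T\omega/2)/T\omega)^2$ against $\mu_n^{(1)}$. Under the hypotheses of Theorem~\ref{t:deloc}, $M_T$ therefore tends to zero in probability as $n\to\infty$ and then $T\to\infty$. On the other hand, $M_T$ is at least the Gibbs average of $n^{-1}\sum_i\langle\psi_k,Z_i\psi_k\rangle^2$. For odd $p$, in the localized phase of Theorem~\ref{t:main}, this gives $\inf_TM_T\ge1-2/p-o(1)$ in probability.
\end{remark}

\section{Convergence to the Self-Consistent Equation}\label{s:limit}

\subsection{Path Integrals}
Expanding in powers of $\Gamma$ gives
\begin{equation}\label{e:path}
\cZ=(2\cosh\beta\Gamma)^n\int\exp\Big(-\int_\bbS U\big(\mathbf z(\tau)\big)\,d\tau\Big)P^{\otimes n}(d\mathbf z),\qquad\mathbf z=(z_1,\dots,z_n).
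\end{equation}
Averaging over $U$, we are led to the probability measure
\[
\mathbf P_n(d\mathbf z)\propto\exp\Big(\frac n2\iint c_n^{\,p}\Big)P^{\otimes n}(d\mathbf z),\qquad c_n(\tau,\tau')=\frac1n\sum_{i=1}^nz_i(\tau)z_i(\tau'),
\]
whose expectation we denote by $\mathbf E_n$. The same expansion shows that, for all $s$ and $\tau$,
\begin{equation}\label{e:laplace}
\hat\mu_n^{(k)}(\tau)=\mathbf E_n\big[c_n(s,s+\tau)^k\big].
\end{equation}

The next proof combines the second moment bound of \cite{LRRS21} with a standard argument from \cite[Section 2.2]{Tal11}.

\begin{proof}[Proof of Lemma~\ref{l:Z}]
Let $\mathbf z,\mathbf z'$ be independent with law $\mathbf P_n$, and set $\Xi=n\iint R(\mathbf z(\tau),\mathbf z'(\tau'))^p$. The measure $\mathbf P_n$ is invariant under each map $z_i\mapsto-z_i$. Hence, for fixed times, this overlap is an average $R_0$ of $n$ independent signs. Choose $s>1$ with $2s\beta^2<1$. By Jensen's inequality,
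\[
\E e^{s|\Xi|}\le\E e^{s\beta^2nR_0^2}\le(1-2s\beta^2)^{-1/2}.
\]
By \eqref{e:path}, we have $\E[\cZ^2]=(\E\cZ)^2\,\E e^\Xi$ and $\E|\nabla_J\cZ|^2=(\E\cZ)^2\,\E[\Xi e^\Xi]$. The inequalities of Paley--Zygmund and Markov now give constants $c,C>0$ such that the set
\[
\mathcal J=\big\{J:\cZ\ge\E[\cZ]/2,\ |\nabla_J\cZ|\le C\,\E\cZ\big\}
\]
has probability at least $c$. Since $\ln\cZ$ is convex in $J$, we have $\ln\cZ\ge\ln(\E[\cZ]/2)-2C\operatorname{dist}(J,\mathcal J)$. This distance is tight by Gaussian concentration, which proves the first claim.

The mean squared overlap of two Gibbs samples, multiplied by $(\cZ/\E\cZ)^2$, has expectation $\E[R(\mathbf z(0),\mathbf z'(0))^2e^\Xi]$. This tends to zero by H\"older's inequality, which proves the second claim.

For the last claim, note that $\cZ_0(\beta')\le\Tr e^{-\beta'H}\le e^{|\beta'|\Gamma n}\cZ_0(\beta')$ and $\E\cZ_0(\beta')=Ne^{n\beta'^2/2}$ for all real $\beta'$. Let $\eps=2\sqrt\Gamma$. Given $H$, the probability that $\mp(n^{-1}\lambda^{(\beta)}+\beta)\ge\eps$ is at most
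\[
e^{\mp\eps(\beta\pm\eps)n}\,\Tr e^{-(\beta\pm\eps)H}/\cZ.
\]
By Markov's inequality and the first claim, this is at most $e^{(\Gamma-\eps^2/2)n+o(n)}$ with probability tending to one.
\end{proof}

\subsection{The Variational Problem}
We need a strict form of Griffiths' inequalities, which we prove by Ginibre's duplication method \cite{Gin70}.

\begin{lemma}\label{l:griffiths}
Let $\kappa\ge0$ be bounded. Then $E_\kappa[z(a)z(b)]>0$ for all $a,b\in\bbS$. For distinct $a,b,c,d\in\bbS$, the covariance of $z(a)z(b)$ and $z(c)z(d)$ under $P_\kappa$ is strictly positive.
\end{lemma}

\begin{proof}
For $0\le\tau_1\le\dots\le\tau_{2m}\le\beta$, a transfer matrix computation gives
\begin{equation}\label{e:moments}
\int z(\tau_1)\cdots z(\tau_{2m})\,P(dz)=\frac{\cosh(\Gamma(\beta-2\ell))}{\cosh\beta\Gamma}>0,\qquad\ell=\sum_{j=1}^m(\tau_{2j}-\tau_{2j-1}).
\end{equation}
The first claim follows by expanding the exponential in $P_\kappa$.

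For the second, let $z,z'$ be independent with law $P_\kappa$, and set $\zeta=zz'$. The covariance equals
\[
\E\big[z(a)z(b)z(c)z(d)\,(1-\zeta(c)\zeta(d))\big].
\]
Almost surely $z$ and $z'$ have no common jump, so $z$ is constant on each arc between consecutive jumps of $\zeta$. Given $\zeta$, its values on these arcs form a finite Ising model. The couplings are integrals of $\kappa(\tau,\tau')(1+\zeta(\tau)\zeta(\tau'))$, which is nonnegative. Hence the conditional expectation of $z(a)z(b)z(c)z(d)$ is nonnegative. With positive probability, there are exactly two arcs, each containing two of the four points, and $c$ and $d$ lie on different arcs. On this event the integrand equals $2$.
\end{proof}

For a probability measure $\rho$ on paths, let $c_\rho(\tau,\tau')=\int z(\tau)z(\tau')\,\rho(dz)$. We regard paths as elements of the closed set of $\pm1$-valued functions in $L^2(\bbS)$. Then $\rho\mapsto c_\rho\in L^2(\bbS^2)$ is continuous for the weak topology. Let $\mathcal C$ be the set of kernels $c_\rho$ such that $\rho$ maximizes
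\[
\mathcal E(\rho)=\frac12\iint c_\rho^{\,p}-\Ent(\rho\,|\,P),
\]
where $\Ent$ is the relative entropy. By Sanov's theorem and Varadhan's lemma \cite{DZ98}, the laws of $c_n$ under $\mathbf P_n$ are tight in $L^2(\bbS^2)$, and every limit is supported on $\mathcal C$. For a kernel $k$, we write $T(k)=c_\rho$, where $\rho=P_{pk^{p-1}}$.

\begin{lemma}\label{l:max}
Every $c\in\mathcal C$ is continuous, depends only on $\tau-\tau'$, and satisfies $c=T(c)$. If $c,c'\in\mathcal C$, then $c\le c'$ or $c'\le c$.
\end{lemma}

\begin{proof}
Let $M=\max\mathcal E$, and define
\[
\Phi(k)=\ln\int\exp\Big(\frac p2\iint k(\tau,\tau')^{p-1}z(\tau)z(\tau')\Big)P(dz)-\frac{p-1}2\iint k^p.
\]
Suppose that $0\le k\le1$, and let $\rho=P_{pk^{p-1}}$. Since $T(k)>0$, Young's inequality gives
\begin{equation}\label{e:young}
\Phi(k)=\frac12\iint\big(pk^{p-1}T(k)-(p-1)k^p\big)-\Ent(\rho\,|\,P)\le\mathcal E(\rho)\le M.
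\end{equation}
Equality requires that $k=T(k)$ almost everywhere.

Now let $\rho$ be a maximizer and $c=c_\rho$. We differentiate $\mathcal E((1-\eps)\rho+\eps\rho')$ at $\eps=0$ and use the convexity of the entropy. This shows that $\rho$ maximizes $\rho'\mapsto\frac p2\iint c^{p-1}c_{\rho'}-\Ent(\rho'\,|\,P)$, so $\rho=P_{pc^{p-1}}$. Thus $c=T(c)$ is continuous and equals one on the diagonal, and $\Phi(c)=M$.

If $p$ is odd, then $c>0$ by Lemma~\ref{l:griffiths}. If $p$ is even, then \eqref{e:moments} gives $\Phi(c)\le\Phi(|c|)$. So equality holds in \eqref{e:young}, and $|c|=T(|c|)>0$. By continuity, we again have $c>0$.

Next, let $c,c'\in\mathcal C$. Write $\kappa=pc^{p-1}$ and $\kappa'=p(c')^{p-1}$, and set $\kappa_1=(\kappa-\kappa')_+$ and $\kappa_2=(\kappa'-\kappa)_+$. Then
\[
\Phi(c\vee c')+\Phi(c\wedge c')-\Phi(c)-\Phi(c')=\frac14\int_0^1\!\!\int_0^1\Cov_{s,t}\Big(\iint\kappa_1zz,\iint\kappa_2zz\Big)\,ds\,dt,
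\]
where the covariance is taken under $P_{\kappa\wedge\kappa'+s\kappa_1+t\kappa_2}$. The left side is nonpositive by \eqref{e:young}. By Lemma~\ref{l:griffiths}, the right side is positive unless $\kappa_1=0$ or $\kappa_2=0$. So $c$ and $c'$ are comparable.

Finally, $\mathcal C$ is invariant under rotations of $\bbS$. A rotation of $c$ is comparable with $c$ and has the same integral, so it equals $c$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition~\ref{p:limit}]
Since $\|[H,Z_i]\|=2\Gamma$, the second moment of $\mu_n^{(k)}$ is at most $4k^2\Gamma^2$. We may therefore pass to a subsequence along which both measures converge weakly, and $c_n$ converges in law to a random element $c$ of $\mathcal C$. We write $c=c(\tau-\tau')$.

We first show that $c$ is a Laplace transform. Let $I=[0,\beta/2]$, and let $a_\pm$ be the integral of $c_n$ over $(\pm I)^2$. Consider the path measure in \eqref{e:path} for fixed $U$. Given $\mathbf z(0)$ and $\mathbf z(\beta/2)$, the paths $\mathbf z(\tau)$ and $\mathbf z(-\tau)$, $\tau\in I$, are independent and identically distributed. Hence, for all real continuous functions $\theta$ and $w$,
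\[
\mathbf E_n\Big[\theta(a_+)\theta(a_-)\iint_{I^2}w(\tau)w(\tau')\,c_n(\tau,-\tau')\Big]\ge0.
\]
In the limit, both $a_+$ and $a_-$ become $a=\iint_{I^2}c$. Since $\mathcal C$ is totally ordered and its elements are rotation invariant, $a$ determines $c$. As $\theta$ is arbitrary, the kernel $c(\tau+\tau')$ is almost surely positive semidefinite on $I^2$. By Widder's theorem \cite{Wid34}, this implies that $c(\tau)=\int e^{-\tau\omega}\mu(d\omega)$ on $(0,\beta)$ for a positive measure $\mu$. It is a probability measure because $c(0+)=1$, and it is balanced because $c(\beta-\tau)=c(\tau)$.

For $0<\tau<\beta$, the function $e^{-\tau\omega}$ has norm one in $L^{\beta/\tau}(\mu_n^{(k)})$. So $\hat\mu_n^{(k)}(\tau)$ converges to the Laplace transform of the weak limit. Integrating \eqref{e:laplace} against test functions of $s$ and $\tau$, we identify this limit as $\E[c(\tau)^k]$. Thus $\mu_n^{(k)}\to\E[\mu^{*k}]$. In particular, $\mu$ almost surely has a finite second moment. It is self-consistent because $c=T(c)$.
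\end{proof}

\section{Atoms of Self-Consistent Measures}\label{s:atoms}

This section proves Proposition~\ref{p:atoms}. We fix a self-consistent measure $\mu$ and set
\[
\nu=p\mu^{*(p-1)},\qquad\kappa=\hat\nu,\qquad v=\nu(\{0\}).
\]

\subsection{The Limiting Model}
Let $\mathcal F$ be the bosonic Fock space over $L^2(\nu)$, with vacuum $\Omega_{\mathcal F}$ and number operator $\mathcal N$. Inner products are antilinear in the first argument. Define the closed real subspace
\[
\fk=\big\{f\in L^2(\nu):f(-\omega)=\overline{f(\omega)}\big\}.
\]
For $f\in\fk$, we set $f_t(\omega)=e^{\iu t\omega}f(\omega)$, $\phi(f)=a^*(f)+a(f)$, and $W(f)=e^{\iu\phi(f)}$. Then $[\phi(f),\phi(g)]=2\iu\Im\langle f,g\rangle$.

We write $e_t(\omega)=e^{\iu t\omega}$. The real span of these functions is dense in $\fk$. Indeed, if $f\in\fk$ and $\operatorname{Re}\langle f,e_t\rangle=0$ for all $t$, then the measure $\bar f(\omega)(1+e^{-\beta\omega})\nu(d\omega)$ has vanishing Fourier transform.

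Let $M_2$ be the space of $2\times2$ complex matrices with the Hilbert--Schmidt inner product. The Pauli matrices $X,Y,Z$ act on it by left multiplication. Let $\cM$ be the von Neumann algebra on $M_2\otimes\mathcal F$ generated by these matrices and the operators $W(f)$, and let $\cM'$ be its commutant. Let $L_0$ be the second quantization of multiplication by $\omega$, and define
\[
\Omega_0=2^{-1/2}\mathrm{Id}\otimes\Omega_{\mathcal F},\qquad V=-\Gamma X-Z\phi(e_0),\qquad\alpha_t(B)=e^{\iu t(L_0+V)}Be^{-\iu t(L_0+V)}.
\]
We call $\bar\phi=\phi(\one_{\{0\}})$ the \emph{static field}. Finally, we set $\cD=\bigcap_{s>0}\operatorname{dom}(e^{s\mathcal N})$.

The next lemma collects standard facts about this spin-boson model. Details and references are given in Appendix~\ref{a:model}.

\begin{lemma}\label{l:model}
The vector $\Omega_0$ is cyclic and separating for $\cM$, the group $e^{\iu tL_0}$ normalizes $\cM$, and each $\alpha_t$ is an automorphism of $\cM$. The center of $\cM$ consists of the bounded functions of $\bar\phi$, and it is fixed by $\alpha_t$. Moreover, there exist a cyclic and separating unit vector $\Omega\in\cD$ and a self-adjoint operator $L$ with the following properties.
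\begin{enumerate}
\item We have $L\Omega=0$ and $\alpha_t(B)=e^{\iu tL}Be^{-\iu tL}$ for $B\in\cM$. The modular operator of $\Omega$ is $e^{-\beta L}$.
\item We have $\|\phi(f)^k\Omega\|\le(C\sqrt k\,\|f\|)^k$ for all $f\in\fk$ and $k\ge1$.
\item On $\cD$, we have
\begin{gather}
\partial_t\alpha_t(Z)=-2\Gamma\alpha_t(Y),\qquad\partial_t\alpha_t(Y)=\alpha_t\big(2\Gamma Z-2X\phi(e_0)\big),\label{e:spin}\\
\alpha_t\big(\phi(f_{-t})\big)=\phi(f)+\int_0^tg_f(u)\,\alpha_u(Z)\,du,\qquad g_f(u)=2\Im\langle e_0,f_{-u}\rangle.\label{e:field}
\end{gather}
\item Let $z$ have law $P_\kappa$ and, given $z$, let $y$ be Gaussian with mean $v\int_\bbS z$ and variance $v$. Then, for $\tau\in[0,\beta]$ and bounded measurable $\theta$,
\[
\|e^{-\tau L/2}Z\Omega\|^2=\E[z(0)z(\tau)],\quad\langle\Omega,\theta(\bar\phi)\Omega\rangle=\E[\theta(y)],\quad\langle\Omega,\theta(\bar\phi)Z\Omega\rangle=\E[\theta(y)z(0)].
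\]
\end{enumerate}
\end{lemma}

By the last item and self-consistency, $\mu$ is the spectral measure of $L$ in the vector $Z\Omega$.

\subsection{Conserved Quantities}
We call $O\in\cM$ an \emph{eigenoperator with frequency $a$} if $\alpha_t(O)=e^{\iu at}O$ for all $t$. For example, the averages $T^{-1}\int_0^Te^{-\iu at}\alpha_t(Z)\,dt$ are bounded and converge on the separating vector $\Omega$. So they converge strongly to an eigenoperator $Z^{[a]}$, which satisfies
\begin{equation}\label{e:Za}
Z^{[a]}\Omega=\one_{\{a\}}(L)Z\Omega,\qquad\|Z^{[a]}\Omega\|^2=\mu(\{a\}).
\end{equation}

Throughout this subsection, $O$ is an eigenoperator with frequency $a$ and $\|O\|\le1$. Let $\mathsf J$ be the modular conjugation of $\Omega$. The operator $O'=e^{\beta a/2}\mathsf JO^*\mathsf J$ belongs to $\cM'$, satisfies $O'\Omega=O\Omega$, and also has frequency $a$. Hence the bounded operator $S=O'-O$ satisfies
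\begin{equation}\label{e:S}
SB\Omega=[B,O]\Omega\quad\text{for }B\in\cM,\qquad Se^{\iu tL}=e^{\iu t(L-a)}S.
\end{equation}
In particular, $B$ commutes with $O$ if and only if $SB\Omega=0$.

We first show that $O$ does not feel modes of the bath that have escaped to infinity.

\begin{lemma}\label{l:escape}
If $f\in\fk$ and $f_t\to0$ weakly as $|t|\to\infty$, then $S\phi(f_t)\Omega\to0$ in norm.
\end{lemma}

\begin{proof}
By Kaplansky's density theorem, there are finite sums $O_k$ of operators $B\,W(g)$, with $B\in M_2$ and $g\in\fk$, such that $\|O_k\|\le1$ and $O_k\Omega_0\to O\Omega_0$. The commutation relations give $\|[O_k,W(f_t)]\|\to0$ for each $k$.

Given $\eps>0$, choose $B'\in\cM'$ with $\|W(f)\Omega_0-B'\Omega_0\|\le\eps$. Then $W(f_t)\Omega_0$ is within $\eps$ of $B'_t\Omega_0$, where $B'_t=e^{\iu tL_0}B'e^{-\iu tL_0}\in\cM'$. Therefore
\[
\big\|[O-O_k,W(f_t)]\Omega_0\big\|\le(1+\|B'\|)\,\|(O-O_k)\Omega_0\|+2\eps
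\]
for all $t$. It follows that $[O,W(f_t)]\Omega_0\to0$. These commutators are bounded in $\cM$, and $\Omega_0$ is separating, so they also tend to zero on $\Omega$.

We apply this conclusion to $\eps f$. Since $S\Omega=0$, we obtain
\[
\|S\phi(f_t)\Omega\|\le\eps^{-1}\|SW(\eps f_t)\Omega\|+\eps\|S\|\,\|\phi(f_t)^2\Omega\|\le o(1)+C\eps,
\]
where $C$ does not depend on $t$ or $\eps$.
\end{proof}

Define a finite measure $m$ on $\R$ by $m(A)=\|S\one_A(L)Z\Omega\|^2$. By \eqref{e:S}, this is the spectral measure of $L-a$ in the vector $[Z,O]\Omega$. It satisfies
\begin{equation}\label{e:dom}
m\le\|S\|^2\mu.
\end{equation}

\begin{lemma}\label{l:singular}
The measure $m$ is singular with respect to $\chi=|1-e^{-\beta\omega}|\,\nu$.
\end{lemma}

\begin{proof}
Let $A\subset\R$ be a Borel set with $A=-A$, and let $f(\omega)=\iu\operatorname{sgn}(\omega)\one_A(\omega)$. Then $f\in\fk$. Since $\nu$ is balanced, $g_f(u)=\int_Ae^{-\iu u\omega}\chi(d\omega)$. Applying \eqref{e:field} to $\Omega$ at the times $\pm t$ gives
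\[
\int_{-t}^tg_f(u)\,e^{\iu uL}Z\Omega\,du=e^{\iu tL}\phi(f_{-t})\Omega-e^{-\iu tL}\phi(f_t)\Omega.
\]
We apply $S$ and average over $t\in[0,T]$. The left side becomes $Sh_T(L)Z\Omega$, where
\[
h_T(x)=\int_A\frac{2(1-\cos T(x-\omega))}{T(x-\omega)^2}\,\chi(d\omega)\ge\frac T2\,\chi\big(A\cap[x-T^{-1},x+T^{-1}]\big).
\]
By \eqref{e:S}, we deduce that
\begin{equation}\label{e:fejer}
\|h_T\|_{L^2(m)}\le\frac1T\int_{-T}^T\|S\phi(f_t)\Omega\|\,dt.
\end{equation}

Let $\chi=\chi_{\mathrm{ac}}+\chi_{\mathrm s}$ be the Lebesgue decomposition. First take $A=\R$. The right side of \eqref{e:fejer} is bounded, so Fatou's lemma gives $\liminf_Th_T<\infty$ almost everywhere with respect to $m$. The differentiation theorem for singular measures gives $h_T\to\infty$ almost everywhere with respect to $\chi_{\mathrm s}$. Hence $m\perp\chi_{\mathrm s}$.

Next, let $A$ be the complement of a symmetric Lebesgue null set that carries the singular part of $\nu$. By the Riemann--Lebesgue lemma and Lemma~\ref{l:escape}, the right side of \eqref{e:fejer} tends to zero. So $\liminf_Th_T=0$ almost everywhere with respect to $m$. By Lebesgue's differentiation theorem, $\liminf_Th_T>0$ almost everywhere with respect to $\chi_{\mathrm{ac}}$. Hence $m\perp\chi_{\mathrm{ac}}$.
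\end{proof}

\begin{lemma}\label{l:central}
If $\mu\ll\nu$, then every eigenoperator lies in the center of $\cM$.
\end{lemma}

\begin{proof}
By \eqref{e:dom}, we have $m\ll\nu$. Since $\nu$ and $\chi$ are equivalent away from zero, Lemma~\ref{l:singular} shows that $m$ is concentrated at zero. By \eqref{e:Za} and \eqref{e:S}, $O$ therefore commutes with $\tilde Z=Z-Z^{[0]}$. We also have $SLZ\Omega=0$, so \eqref{e:spin} shows that $O$ commutes with $Y$. This is where we use $\Gamma\ne0$.

These conclusions hold for every eigenoperator, so $Z^{[0]}$ commutes with $Y$. The relation $Z+YZY=0$ then gives
\[
Z^{[0]}=-\tfrac12\big(\tilde Z+Y\tilde ZY\big).
\]
Hence $O$ commutes with $Z^{[0]}$, and therefore with $Z$. Being an eigenoperator, it commutes with the algebra $\mathcal A$ generated by all $\alpha_t(X)$, $\alpha_t(Y)$, and $\alpha_t(Z)$. Thus $S$ vanishes on the closure $\mathcal K$ of $\mathcal A\Omega$.

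It remains to show that $\mathcal K$ is the whole space. Let $\Psi\in\mathcal K\cap\cD$. Then $\partial_t\alpha_t(Y)\Psi\in\mathcal K$, so $\alpha_t(\phi(e_0))\Psi\in\mathcal K$ by \eqref{e:spin}. Using \eqref{e:field} with $f=e_t$, we get $\phi(e_t)\Psi\in\mathcal K\cap\cD$. By induction, $\phi(f)^k\Omega\in\mathcal K$ for all $k$ and all $f$ in the real span of the functions $e_t$. By the second item of Lemma~\ref{l:model}, we have $W(f)\Omega\in\mathcal K$ for such $f$, and by density for all $f\in\fk$. Since $\mathcal K$ is invariant under $M_2$ and $\Omega$ is cyclic, the claim follows. So $S=0$, and $O$ is central by \eqref{e:S}.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition~\ref{p:atoms}]
Let $(z,y)$ be as in Lemma~\ref{l:model}, and set $\bar z=\beta^{-1}\int_\bbS z$. Then $y=v\beta\bar z+\sqrt v\,g$, with $g$ a standard Gaussian variable independent of $z$. By rotation invariance, $\E[z(0)\,|\,y]=\E[\bar z\,|\,y]$.

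Suppose that $\mu$ has an atom at $a$. Being balanced, it also has one at $-a$. We claim that $\mu^{*(p-2)}(\{0\})>0$, where $\mu^{*0}=\delta_0$. This is clear if $p$ is even. If $p$ is odd, then $v=p\mu^{*(p-1)}(\{0\})>0$. In this case $\E[y\bar z]=v\beta\,\E[\bar z^2]>0$, so $\E[z(0)\,|\,y]$ is not identically zero. Hence $Z\Omega$ is not orthogonal to all of the invariant vectors $\theta(\bar\phi)\Omega$. This gives $\mu(\{0\})>0$, which proves the claim.

It follows that $\nu\ge p\,\mu^{*(p-2)}(\{0\})\,\mu$, so Lemma~\ref{l:central} applies. The operator $Z^{[a]}$ is nonzero by \eqref{e:Za}. It is central, hence fixed by $\alpha_t$, so $a=0$. Thus the only atom of $\mu$ is at zero, and $v=pq^{p-1}$.

The operator $Z^{[0]}$ is a function of $\bar\phi$, and $Z\Omega-Z^{[0]}\Omega$ is orthogonal to every vector $\theta(\bar\phi)\Omega$. By Lemma~\ref{l:model}, this function is $\E[\bar z\,|\,y]$. Since $\bar z$ is symmetric, we have $\E[\bar z\,|\,y,|\bar z|]=|\bar z|\tanh(\beta|\bar z|y)$. Jensen's inequality and the monotonicity of $F$ now give
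\[
q=\E\big[\E[\bar z\,|\,y]^2\big]\le\E\big[\bar z^2\tanh^2(\beta|\bar z|y)\big]=\E\big[\bar z^2F(\beta^2v\bar z^2)\big]\le F(\beta^2pq^{p-1}).\qedhere
\]
\end{proof}

\section{Localization}\label{s:loc}

\subsection{Absence of Resonances}
For $\sigma\in\Sigma_n$, define
\[
\mathrm{In}(\sigma)=\{\sigma':\varrho(\sigma,\sigma')\ge1-5r/2\},\qquad\mathrm{Out}(\sigma)=\{\sigma':\varrho(\sigma,\sigma')\le1-7r/2\},
\]
and let $\mathrm{Mid}(\sigma)$ be the set of remaining configurations. We write $H_A$ for the restriction of $H$ to $\ell^2(A)$.

\begin{lemma}\label{l:resonance}
With probability tending to one, the spectra of $H_{\mathrm{In}(\sigma)}$ and $H_{\mathrm{Out}(\sigma)}$ are at distance greater than $2N^{-8}$ for every $\sigma$.
\end{lemma}

\begin{proof}
Fix $\sigma$, and write $U(\sigma')=xR(\sigma,\sigma')^p+\tilde U(\sigma')$, where $x=U(\sigma)$ is independent of $\tilde U$. Condition on $\tilde U$. By the min-max principle, each ordered eigenvalue of $H_{\mathrm{In}(\sigma)}$ increases with $x$ at rate at least $(1-5r/2)^p$. Each ordered eigenvalue of $H_{\mathrm{Out}(\sigma)}$ increases at rate at most $(1-7r/2)^p$. The difference of two such eigenvalues therefore increases at a rate bounded below independently of $n$. The density of $x$ is at most one, so this difference lies in $[-2N^{-8},2N^{-8}]$ with probability at most $CN^{-8}$. We conclude by a union bound over at most $N^3$ choices.
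\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:loc}]
We work on the event in Lemma~\ref{l:resonance}, with $n$ large. Let $(\lambda,\psi)$ be an eigenpair. Suppose that some protected $\sigma$ satisfies $|U(\sigma)-\lambda|\le2\Gamma n$ and $|\psi(\sigma)|\ge N^{-1}$. We claim that $\psi$ is localized with width $4r$.

On the shell $\{1-4r\le\varrho(\sigma,\cdot)\le1-2r\}$, we have $U-\lambda\ge bn/2$. The eigenvalue equation shows that, at each point of the shell, $|\psi|$ is at most $2\Gamma/b$ times its maximum over the neighboring points. The Hamming distance from $\mathrm{Mid}(\sigma)$ to the complement of the shell is at least $rn/4$. Iterating, we obtain
\[
|\psi(\sigma')|\le(2\Gamma/b)^{rn/4}\le N^{-10}\qquad\text{for }\sigma'\in\mathrm{Mid}(\sigma).
\]
The outer boundaries of $\mathrm{In}(\sigma)$ and $\mathrm{Out}(\sigma)$ lie in $\mathrm{Mid}(\sigma)$. Hence $\|(H_A-\lambda)\one_A\psi\|\le N^{-9}$ when $A$ is either of these two sets. If $\|\one_A\psi\|\ge N^{-1}$ for both, then both spectra meet $[\lambda-N^{-8},\lambda+N^{-8}]$, which is excluded. Since $\sigma\in\mathrm{In}(\sigma)$, the mass of $\psi$ outside $\mathrm{In}(\sigma)$ is at most $2N^{-2}$. This proves the claim.

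Now suppose that $\psi_k$ is not localized with width $4r$. Since $\|(U-\lambda_k)\psi_k\|\le\Gamma n$, at least $3/4$ of its mass lies on the set $\{|U-\lambda_k|\le2\Gamma n\}$. By the claim, the protected points of this set carry mass at most $N^{-1}$. Therefore
\[
e^{-\beta\lambda_k}\le2e^{2\beta\Gamma n}\sum_{\sigma\in\mathcal U}\psi_k(\sigma)^2e^{-\beta U(\sigma)}.
\]
We sum over such $k$, using $\sum_k\psi_k(\sigma)^2=1$, and divide by $\cZ\ge\cZ_0(\beta)$.
\end{proof}

\subsection{Energy Barriers}
We use the following result of Talagrand \cite{Tal00}. For every $\beta_1<\sqrt{2\ln2}$ and all sufficiently large $p$,
\begin{equation}\label{e:talagrand}
\lim_{n\to\infty}n^{-1}\ln\cZ_0(\beta)=\ln2+\beta^2/2\quad\text{in probability, for all }\beta\in[0,\beta_1].
\end{equation}
The derivative of $\ln\cZ_0$ is at most $\max_\sigma(-U(\sigma))$. So \eqref{e:talagrand} also gives $\max_\sigma(-U(\sigma))\ge(\beta_1-o(1))n$ with probability tending to one.

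\begin{proof}[Proof of Lemma~\ref{l:barrier}]
Fix $\sigma$. We first find $c\in(0,1/2)$, independent of $p$, such that
\begin{equation}\label{e:cond}
\P\big(\sigma\in\mathcal U\,\big|\,U(\sigma)=-un\big)\le2(n+1)e^{-cu^2n}\qquad\text{for all }u\ge(1-c)\beta_0.
\end{equation}
Let $x\in[r,2r]$ and $\vartheta=(1-2x)^p$. At most $2e^{nh(x)}$ configurations $\sigma'$ satisfy $\varrho(\sigma,\sigma')=1-2x$, where $h(x)=x\ln(e/x)$. For each of them, $U(\sigma')$ is conditionally Gaussian with mean $-\vartheta un$ and variance $(1-\vartheta^2)n$. If $(1-\vartheta)u>b$, then $U(\sigma')<U(\sigma)+bn$ has conditional probability at most $e^{-nI}$, where
\[
I=\frac{((1-\vartheta)u-b)^2}{2(1-\vartheta^2)}.
\]
It therefore suffices to show that $(1-\vartheta)u>b$ and $I-h(x)\ge cu^2$.

Consider the first choice of parameters, and let $u\ge(1+\delta/2)\fB$. We have $xp\in[K,2K]$ and $1-\vartheta\ge2xp(1-2K)\ge K$. Hence $b\le K(1-\vartheta)u$, and
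\[
I\ge\frac{(1-K)^2(1-\vartheta)u^2}4\ge(1-4K)\frac{xp\,u^2}2.
\]
For large $p$, we also have $h(x)\le x\ln(ep/K)\le(1+K)xp\,\fB^2/2$. Choose $K$ so small that $1-4K-(1+K)(1+\delta/2)^{-2}\ge2K$. Then $I-h(x)\ge K^2u^2$, and \eqref{e:cond} holds with $c=\min\{K^2,\delta/4\}$.

For the second choice, let $u\ge1/4$, and let $p$ be so large that $\vartheta\le1/20$. Then $(1-\vartheta)u-b\ge0.7u$, so $I\ge0.24u^2$. Further, $h(x)\le1/400\le0.04u^2$. Thus \eqref{e:cond} holds with $c=1/5$.

Now let $\beta\ge\beta_0$, and set $\cZ_{\mathcal U}(\beta)=\sum_{\sigma\in\mathcal U}e^{-\beta U(\sigma)}$. Tilting by $e^{-\beta U(\sigma)}$ makes $u$ Gaussian with mean $\beta$ and variance $1/n$, and does not change the conditional law given $u$. By \eqref{e:cond}, for large $n$,
\[
\E\cZ_{\mathcal U}(\beta)\le Ne^{n\beta^2/2}\Big(e^{-c^2\beta^2n/2}+2(n+1)e^{-c\beta^2n/4}\Big)\le Ne^{n\beta^2/2}e^{-c_1\beta^2n},\qquad c_1=\frac{c^2}4.
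\]
Choose $\beta_1\in(1,\sqrt{2\ln2})$ with $\ln2\le(1/2+c_1/4)\beta_1^2$. Let $p$ be so large that \eqref{e:talagrand} holds and $\beta_0\le1$. If $\beta\le\beta_1$, then Markov's inequality and \eqref{e:talagrand} give $G_\beta(\mathcal U)\le e^{-c_1\beta^2n/2}$ with probability tending to one.

If $\beta>\beta_1$, we use that $\beta^{-1}\ln\cZ_{\mathcal U}(\beta)$ is nonincreasing in $\beta$. With probability tending to one,
\[
\frac{\ln\cZ_{\mathcal U}(\beta)}{\beta n}\le\frac{\ln2+(1/2-3c_1/4)\beta_1^2}{\beta_1}\le\Big(1-\frac{c_1}2\Big)\beta_1,\qquad\frac{\ln\cZ_0(\beta)}{\beta n}\ge\Big(1-\frac{c_1}4\Big)\beta_1.
\]
In both cases, the lemma follows with $c_0=c_1/4$.
\end{proof}

\appendix

\section{The Spin-Boson Model}\label{a:model}

This appendix proves Lemma~\ref{l:model}. We use that $\nu$ is balanced and has finite mass and finite second moment. We make no assumption on its regularity.

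\subsection{The Equilibrium State}
The map $(jf)(\omega)=e^{-\beta\omega/2}\overline{f(-\omega)}$ is an antiunitary involution of $L^2(\nu)$, and $\fk$ is the set of fixed points of $je^{-\beta\omega/2}$. Thus $\fk$ is a standard subspace with modular operator $e^{-\beta\omega}$. For such a subspace, the vacuum is cyclic and separating for the algebra generated by the $W(f)$, and its modular data are the second quantizations of those of $\fk$ \cite{Ara63,EO73}. Further, the center is generated by those $W(f)$ with $\Im\langle f,g\rangle=0$ for all $g\in\fk$ \cite{Ara63}. Since $\beta>0$, these $f$ are the real multiples of $\one_{\{0\}}$. The field $\bar\phi$ commutes with $L_0$ and $V$, so the center is fixed by $\alpha_t$.

We now apply the following theorem of Derezi\'nski, Jak\v si\'c, and Pillet \cite{DJP03}. Suppose that $\Omega_0$ has modular operator $e^{-\beta L_0}$ and modular conjugation $\mathsf J$. Let $V$ be self-adjoint and affiliated with $\cM$, with $\Omega_0\in\operatorname{dom}(e^{-\beta V/2})$. Suppose that $\mathsf K=L_0+V$ and $L=L_0+V-\mathsf JV\mathsf J$ are essentially self-adjoint on the intersections of the domains of their terms. Then $e^{\iu t\mathsf K}$ and $e^{\iu tL}$ induce the same automorphisms of $\cM$. Moreover, $\Omega_V=e^{-\beta\mathsf K/2}\Omega_0$ is well defined, cyclic, and separating, it satisfies $L\Omega_V=0$, and its modular operator is $e^{-\beta L}$.

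In our case, the domain condition holds because $\phi(e_0)$ is Gaussian in the vacuum. The two operators are essentially self-adjoint by Nelson's commutator theorem \cite[Theorem X.37]{RS75}. The comparison operator is one plus the second quantization of $1+|\omega|$, and the theorem applies because $(1+|\omega|)e_0$ and $(1+|\omega|)je_0$ lie in $L^2(\nu)$. Setting $\Omega=\Omega_V/\|\Omega_V\|$ proves the first item.

\subsection{Dyson Expansions}
We have $\|\phi(f)\Psi\|\le2\|f\|\,\|(\mathcal N+1)^{1/2}\Psi\|$. Hence the Dyson series for $e^{\iu t\mathsf K}e^{-\iu tL_0}$, in powers of $-\Gamma X-Z\phi(e_u)$, converges on $\cD$ and preserves $\cD$. Termwise differentiation and the commutation relations give \eqref{e:spin} and \eqref{e:field}.

Next, we have $e^{\iu tL}Z\Omega_V=e^{\iu t\mathsf K}Ze^{-(\beta/2+\iu t)\mathsf K}\Omega_0$. We expand the right side in powers of $V$ and apply Wick's theorem. All contractions have the form $\int e^{-w\omega}\nu(d\omega)$ with $0\le\operatorname{Re}w\le\beta$, and are bounded by $\nu(\R)$. So the series converges absolutely and continues analytically to $0\le\Im t\le\beta/2$. At $t=\iu\tau$, it yields the usual Feynman--Kac formula (compare \cite{FNV88}),
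\begin{equation}\label{e:FK}
e^{-\tau L}Z\Omega_V=2^{-1/2}\int z(\tau)\exp\Big(\frac12\iint_{[0,\beta/2]^2}\kappa zz\Big)\,|z(0)\rangle\langle z(\beta/2)|\otimes e^{a^*(\gamma_z)}\Omega_{\mathcal F}\,dz.
\end{equation}
Here $dz$ gives weight $\Gamma^k$ to paths on $[0,\beta/2]$ with $k$ jumps, and $\gamma_z(\omega)=\int_0^{\beta/2}z(u)e^{-u\omega}du$. Omitting the factor $z(\tau)$ gives the formula for $\Omega_V$.

We have $\|\gamma_z\|\le\beta\nu(\R)^{1/2}/2$ for all $z$. So $\Omega$ is an integrable superposition of exponential vectors with bounded arguments. This implies $\Omega\in\cD$ and the second item.

The inner product of two such exponential vectors is
\[
\exp\langle\gamma_z,\gamma_{z'}\rangle=\exp\Big(\iint_{[0,\beta/2]^2}\kappa(u+u')\,z(u)z'(u')\,du\,du'\Big).
\]
Taking inner products of the vectors in \eqref{e:FK} therefore joins two paths into one periodic path, with weight proportional to $P_\kappa$. This proves the first identity in the last item.

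For the other two, decompose $L^2(\nu)$ into the span of $\one_{\{0\}}$ and its orthogonal complement. Then $\bar\phi$ acts as multiplication by a centered Gaussian variable $y$ of variance $v$. For fixed $y$, the same expansion gives $z$ the weight $\exp(y\int z+\frac12\iint(\kappa-v)zz)$ with respect to $P$. Completing the square in $y$ gives the stated joint law.

\end{document}
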